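\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\lra}{\longrightarrow}

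\title{Rational homotopy types of smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55P62, 32S35, 14F42, 14R10.}
\keywords{Rational homotopy, weight filtration, realization problem, affine varieties, sprays, cell attachments.}

\begin{document}

\begin{abstract}
Let $K$ be a simply connected finite complex. By a theorem of Morgan, if $K$ has the rational homotopy type of a smooth complex variety, then it has a model graded by weights, with weights between $k$ and $2k$ on $H^k$. We prove a converse: if the weights can be chosen even and smaller than $2k$, then $K$ has the rational homotopy type of a smooth affine variety. In particular, every connected finite-dimensional commutative $\QQ$-algebra in even degrees is the cohomology ring of such a variety. The same method shows that every simply connected closed $4$-manifold is homotopy equivalent to a smooth affine variety. An example shows that the converse fails if the weight $2k$ is allowed.
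\end{abstract}

\maketitle

\section{Introduction}

Sullivan's functor $\Aa_{pl}$ assigns to a topological space a commutative differential graded algebra (cdga) over $\QQ$, which for simply connected spaces of finite type determines the rational homotopy type. Hodge theory restricts the cdga's that come from complex algebraic varieties. Deligne, Griffiths, Morgan and Sullivan \cite{DGMS} showed that smooth projective varieties are formal. Morgan \cite{Mo} showed that every smooth variety has a model graded by weights, with weights in $[k,2k]$ on $H^k$, and deduced that some finite complexes are not homotopy equivalent to smooth varieties. Cirici and Guill\'en \cite{CG} extended the weight decomposition to singular varieties. Chataur and Cirici \cite{CC} used it to prove that purity implies formality, and that many projective varieties with isolated singularities are formal.

All these results are obstructions. Behind them is the question of which homotopy types actually occur (see \cite{HW} for a recent $p$-adic approach). In this paper we prove that, for even weights other than $2k$, Morgan's obstruction is the only one: \textit{a simply connected finite complex with a model whose weights on $H^k$ are even and lie in $[k,2k)$, for all $k>0$, is rationally homotopy equivalent to a smooth affine variety.} The equivalence holds in all degrees, and the variety has the prescribed weights. The hypothesis is satisfied by every formal complex with even cohomology, by every coformal complex and by every complex of dimension at most four. We do not treat odd weights, and the varieties that we obtain are not projective.

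The variety is built one cell at a time. The closest constructions that we know are those of Asok, Doran and Fasel \cite{ADF}, who found smooth affine models of the motivic spheres $S^{2n,n}$. To pass from spheres to arbitrary complexes one has to represent attaching maps by morphisms, and to attach cells without creating singularities or extra cohomology.

Section \ref{Ssupple} deals with the first point. We isolate a local property of a variety $X$, which we call suppleness, and prove an algebraic Oka principle: every map from a smooth affine variety to a supple affine $X$ in the Zariski $\A^1$-homotopy category is represented by a morphism. Asok, Hoyois and Wendt \cite{AHW1,AHW2} proved such statements, for the Nisnevich topology, for many homogeneous spaces. Our proof uses Gromov's sprays and his localization trick \cite{Gr} (see also \cite{Fo}), together with the idea of Quillen's patching argument \cite{Q2}. Suppleness is close to the uniform retract rationality of Banecki \cite{Ban}. In Section \ref{Scells} we attach cells by means of affine modifications, in the sense of \cite{KZ}, and show that these preserve suppleness. It follows that every finite complex of motivic cells $S^{k,q}$ with $q<k\leq 2q$ is equivalent to a smooth affine variety.

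In Section \ref{Sweights} we lift rational attaching maps to the $\A^1$-homotopy category. For this we construct a weighted differential graded Lie algebra from spaces of maps out of tori. The construction is a twisted Lie algebra in the sense of Barratt \cite{Bar}, and the nilpotence argument behind it follows Cohen's use of null diagonals \cite{Co}. The main theorem and its applications are in Section \ref{Sreal}. Finally, Section \ref{Stop} gives a formal closed $8$-manifold which satisfies Morgan's conditions, with weight $2k$ on $H^k$, and whose cohomology ring is not that of any smooth variety.

\section{Algebraic homotopies into supple varieties}\label{Ssupple}

Varieties are irreducible and defined over $\CC$. We write $Z_g$ for the open subset of $Z$ where a function $g$ does not vanish.

\subsection{The Zariski homotopy category}
Let $\Hh$ be the $\infty$-category of presheaves of spaces on smooth separated $\CC$-schemes of finite type, localized at Zariski covers and at the projections $Z\times\A^1\to Z$. This is the construction of \cite{MV} with the Zariski topology in place of the Nisnevich topology. Colimits are homotopy colimits. A union of two open subsets is their pushout along the intersection, and products commute with colimits in each variable. There is a realization functor $K\mapsto |K|$ to spaces which preserves colimits and finite products, with $|X|=X(\CC)$.

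Let $\GG=\A^1-0$, pointed at $1$, and let $S^{k,q}=S^{k-q}\wedge\GG^{\wedge q}$. Thus $|S^{k,q}|\simeq S^k$, $\PP^1\simeq\A^1/\GG\simeq S^{2,1}$ and $SL_2\simeq\A^2-0\simeq S^{3,2}$. For a finite set $I$, the sum of the suspended projections, taken in a suitable order, is an equivalence
\begin{equation}\label{split}
\Sigma\,\GG^I\stackrel{\sim}{\lra}\bigvee_{\emptyset\neq J\subset I}\Sigma\,\GG^{\wedge J}.
\end{equation}
This is the usual splitting of the suspension of a product, which holds already for presheaves.

\subsection{Sprays}
\begin{defi}
A smooth variety $X$ is \textit{supple} if every point has a Zariski open neighbourhood $U$ whose inclusion factors through an affine space:
$U\xrightarrow{s}\A^m\xrightarrow{\psi}X$.
\end{defi}

Products and retracts of supple varieties are supple. Hence so are the total spaces of vector bundles over supple affine varieties.

\begin{example}\label{codim2}
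Let $W\subset\A^n$ be closed of codimension at least two. Then $U=\A^n-W$ is supple, as one sees with the shears of \cite{Gr,Wi}. Fix $p\in U$. For a general vector $v$, the projection along $v$ is finite on $W$ and separates $p$ from $W$. So there is a $v$-invariant polynomial $g$ which vanishes on $W$ and not at $p$, and the maps $x\mapsto x+\tau g(x)v$ preserve $U$. Apply them to $p$ successively, for a general basis $v_1,\dots,v_n$. This gives $\psi:\A^n\to U$. The $i$-th step changes only the $i$-th coordinate, so $\psi$ has an inverse near $p$.

Let $W$ be defined by $f_1,\dots,f_r$. The affine variety $J=\{(x,u):\sum f_i(x)u_i=1\}$ is a Zariski locally trivial bundle of affine spaces over $U$, so $J\simeq U$ in $\Hh$. The pull-back $\psi^*J$ is a retract of $\A^{n+r}$. Therefore $J$ is supple.
\end{example}

We shall use the following remark several times. Let $X$ and $Z$ be affine varieties and let $F:Z_g\times\A^m\to X$ be a morphism such that $F(-,0)$ extends to $Z$. Then
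\begin{equation}\label{cutoff}
(z,v)\mapsto F(z,g(z)^Nv)\ \text{ is a morphism }Z\times\A^m\to X,\text{ for }N\gg0.
\end{equation}
Indeed, the coordinates of $F$ are polynomials in $v$ whose constant terms are regular on $Z$.

A \textit{spray} on $X$ is a morphism $\sigma:X\times\A^M\to X$ with $\sigma(x,0)=x$. A \textit{section} of $\sigma$ over an open subset of $X\times X$ is a morphism $\xi$ from this subset to $\A^M$ with $\sigma(x,\xi(x,y))=y$ and $\xi(x,x)=0$.

\begin{prop}\label{spray}
A supple affine variety $X$ has a spray with a section over $(X\times X)_Q$, for some function $Q$ equal to $1$ on the diagonal.
\end{prop}
\begin{proof}
If the inclusion of $X_g$ factors as $\psi s$, then $\sigma_g(x,v)=\psi(s(x)+g(x)^Nv)$ is a spray for $N\gg0$, by (\ref{cutoff}). It has the section $\xi_g(x,y)=g(x)^{-N}(s(y)-s(x))$ over $X_g\times X_g$. The constant $1$ is a finite sum of such functions $g$. So it suffices to prove the following: if a spray $\sigma$ has a section $\xi$ near the diagonal of $X_f$, and $g$ is as above, then some spray has a section near the diagonal of $X_{f+g}$. We may assume that $f$, $g$ and $f+g$ are non-zero, and that $\xi$ is defined on $(X\times X)_Q$, where $Q(x,x)$ is a power of $f(x)$.

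Let $B$ be the localization of $\Oo(X\times X)$ at the functions without zeros on the diagonal of $X_{f+g}$. Its maximal ideals are the points of this diagonal, so $Q$ and $g(y)$ are comaximal in $B$. For $L\gg0$ choose $\rho\in Q^LB$ with $1-\rho\in g(y)^LB$. Then $\rho\xi$ has entries in $B$ and vanishes on the diagonal. Put $y'=\sigma(x,\rho\xi)\in X(B)$.

Since $y=\sigma(x,\xi)$, the coordinates of $y'-y$ are divisible by $1-\rho$ in $B[1/Q]$. By comaximality they are divisible by $g(y)^L$ in $B$. They also vanish on the diagonal, so $g(y')/g(y)$ is a unit of $B$. The entries of $\xi_g(y',y)$ are combinations of the coordinates of $y'-y$, with denominators $(g(y')g(y))^b$ for some $b$ independent of $L$. For $L>2b$ they therefore lie in $B$ and vanish on the diagonal. Hence $(\rho\xi,\xi_g(y',y))$ is the required section of the spray $\sigma_g(\sigma(x,v),v')$.
\end{proof}

\subsection{An Oka principle}
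For $Z$ smooth and affine, let $S_X(Z)$ be the simplicial set of morphisms $Z\times\Delta^\bullet\to X$, where $\Delta^n=\{u_0+\dots+u_n=1\}\subset\A^{n+1}$.

\begin{lem}\label{Kan}
If $X$ is supple and affine, then $S_X(Z)$ is a Kan complex.
\end{lem}
\begin{proof}
Let $Y$ be a smooth affine variety and $C\subset Y$ a closed subset. Suppose that $F:Y\times\A^1\to X$ and $f:Y\to X$ satisfy $F(-,0)=f$ on $C$. With $\sigma,\xi,Q$ as in Proposition \ref{spray}, put $g(y)=Q(F(y,0),f(y))$ and
$$F'(y,\tau)=\sigma\big(F(y,g(y)^N\tau),\,\xi(F(y,0),f(y))\big).$$
(If $g=0$ then $C$ is empty, and we take $F'(y,\tau)=f(y)$.) We have $F'(-,0)=f$, so $F'$ is a morphism for $N\gg 0$ by (\ref{cutoff}). On $C$ we have $g=1$ and $\xi=0$, so $F'=F$ on $C\times\A^1$.

A horn in $S_X(Z)$ is a compatible family of morphisms $f_i:Z\times H_i\to X$, where $H_1,\dots,H_n$ are the coordinate hyperplanes of $\A^n$. Suppose that $F:Z\times\A^n\to X$ restricts to $f_j$ for all $j<i$. Apply the above to $Y=Z\times H_i$, $f=f_i$ and $C=Y\cap\bigcup_{j<i}Z\times H_j$. The new morphism restricts to $f_j$ for all $j\leq i$. Starting from any $F$, we fill the horn in $n$ steps.
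\end{proof}

\begin{teo}\label{Oka}
Let $X$ be a supple affine variety and let $Z$ be smooth and affine. Then $S_X(Z)\to\Map_\Hh(Z,X)$ is an equivalence. In particular, every map $Z\to X$ in $\Hh$ is represented by a morphism.
\end{teo}
\begin{proof}
The presheaf $S_X$ is $\A^1$-invariant and $X\to S_X$ is an $\A^1$-equivalence \cite{MV}. By \cite[\S3.3 and \S5.1]{AHW1}, such a presheaf agrees on affine schemes with its localization provided that it sends each cover $Z=Z_f\cup Z_g$ of an affine scheme to a homotopy cartesian square. To check this we may assume that $A=\Oo(Z)$ is a domain and $fg\neq0$, so that $A_f\cap A_g=A$.

Fix a vertex $\ast\in X(A_f)$. We compare the homotopy fibres $\Phi$ and $\Phi'$ over $\ast$ of the maps $S_X(Z)\to S_X(Z_f)$ and $S_X(Z_g)\to S_X(Z_{fg})$. By Lemma \ref{Kan} they can be computed with the usual simplicial path space. Thus an $n$-simplex of $\Phi'$ is a point $x(u)\in X(A_{fg}[u_0,\dots,u_n])$ with $x(0)=\ast$, whose restriction to $\Delta^n$ has coefficients in $A_g$. It lies in $\Phi$ if and only if $x$ has coefficients in $A_f$.

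Let $E\subset\Phi'$ be a finite subcomplex. For $N\gg0$ choose $\rho\in g^NA$ with $1-\rho\in f^NA$. For $x\in E_n$ and a simplex $\alpha:[n]\to[1]$ of the simplicial interval, put
$$x_\alpha(u)=x(\rho^{\alpha(0)}u_0,\dots,\rho^{\alpha(n)}u_n).$$
This is compatible with the simplicial operators. The difference $x_\alpha-x$ is a multiple of $1-\rho$, with denominators bounded independently of $N$. So it has coefficients in $A_g$, and $x_\alpha\in\Phi'$. If $x\in\Phi$ then $x_\alpha\in\Phi$. For $\alpha=1$ we get $x(\rho u)$, which has coefficients in $A_f$ because $x(0)=\ast$. We have deformed the pair $(E,E\cap\Phi)$ into $\Phi$ within the pair $(\Phi',\Phi)$. Hence $\Phi\to\Phi'$ is a weak equivalence.
\end{proof}

\section{Attaching cells to affine varieties}\label{Scells}

The basic operation of this section replaces the fibre over $0$ of $X\times\A^1$ by another variety $D$, glued along an algebraic family of loops in $X$. We then express the attachment of a cell in these terms.

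\begin{prop}\label{gluing}
Let $X$ be a supple affine variety, $D$ a non-empty finite disjoint union of supple affine varieties, and $\gamma:D\times\GG\to X$ a morphism. There is a supple affine variety $P$, stably birational to $X$, which is equivalent in $\Hh$ to the pushout of
$$X\times\GG\xleftarrow{\ (\gamma,\,pr_2)\ }D\times\GG\lra D\times\A^1.$$
\end{prop}
\begin{proof}
Replacing $X$ and the components of $D$ by vector bundles over them, we may assume that their tangent bundles are trivial and that $D$ is equidimensional. Embed $D$ as a closed subset of $\A^m$, with coordinates $y$. Put $Y=X\times\A^m$ and $A=\Oo(Y)[t^{\pm1}]$. Let $\iota(d,t)=(\gamma(d,t),d)\in Y$, and let $I\subset A$ be the ideal of the closed subvariety $\{(\iota(d,t),t)\}\cong D\times\GG$. The module $I/I^2$ is stably free, so after increasing $m$ it is free. Choose $w=(w_1,\dots,w_l)$ in $I$ inducing a basis.

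\smallskip\noindent\textit{Step 1: the variety.}
Let $\Lambda=\CC[y,t^{\pm1}]$, which surjects onto $A/I$. Choose finitely many generators $z$ of $I$ with $A=\Lambda[z]$. Write $z=aw+e$, where $a$ is a matrix over $\Lambda$ and the entries of $e$ lie in $I^2$. For a large integer $k$ define
$$R=\CC[\,t,\ y,\ t^{-2k}w,\ t^{-3k}e\,]\subset A,\qquad P=\Spec R.$$
We write $c$ for various constants independent of $k$. We have $R[1/t]=A$ and $z\in t^{2k-c}R$. An element of $I^j$ is a polynomial in $z$ over $\Lambda$ without terms of degree less than $j$. Hence
\begin{equation}\label{estimate}
\text{each fixed element of }I^j\text{ lies in }t^{2jk-c}R,\text{ for }k\gg0.
\end{equation}
In particular $t^{-3k}e$ and the equations of $D$ lie in $tR$. So the fibre $P_0=\{t=0\}$ is a closed subscheme of $D\times\A^l$, with coordinates $y$ and $t^{-2k}w$. The map $(\iota,t)$ extends to $D\times\A^1\to P$, so $P_0$ contains $D\times0$. Since $P_0$ has pure dimension $\dim Y=\dim D+l$, we get $P_0=D\times\A^l$ as schemes. Therefore $P$ is smooth. For a scheme $T$ over $P$, write $T^*$ for its open subset $\{t\neq0\}$. Then $P^*=Y\times\GG$.

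\smallskip\noindent\textit{Step 2: a chart near $P_0$.}
Let $\sigma,\xi,Q$ be given by Proposition \ref{spray} for $Y$. Cover $D$ by finitely many sets $D_g$, with $g\in\CC[y]$, whose inclusions factor as $\psi s$. Extend $s$ to $\A^m_g$ and compose with $\psi$. After replacing $g$ by a multiple with the same zeros on $D$, this gives a retraction $r:\A^m_g\to D_g$. None of these choices depends on $k$.

Let $p\in Y(A)$ be the tautological point and let $p_0=\iota(r(y),t)\in Y(A_g)$. They are congruent modulo $I$. So $Q_0=Q(p_0,p)$ lies in $1+IA_g$, and over $A'=A_g[1/Q_0]$ we can write
$$\xi(p_0,p)=g(d)^{-b}\,\theta(d,t)\,w+\epsilon,\qquad d=r(y).$$
Here $\theta$ is a matrix of functions on $D\times\GG$ and $\epsilon$ has entries in $I^2A'$. Let $\ell(d,t)\zeta$ be the linear term in $\zeta$ of $w(\sigma(\iota(d,t),\zeta),t)$. Reducing the identity $\sigma(p_0,\xi(p_0,p))=p$ modulo $I^2$ gives $\ell\theta=g^b\cdot\mathrm{id}$ on $D_g\times\GG$. After increasing $b$, this holds on $D\times\GG$.

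Let $V=D\times\A^1\times\A^l\times\A^M$, and define $\phi:V^*\to Y\times\GG$ by
$$\phi(d,t,u,v)=\big(\sigma(\iota(d,t),\ t^{2k}\theta(d,t)u+t^{3k}v),\ t\big).$$
Expanding in the second argument of $\sigma$, we find
$$\phi^*y\equiv d\bmod t^{2k-c},\qquad \phi^*w\equiv t^{2k}g(d)^bu\bmod t^{3k-c},\qquad \phi^*e\equiv0\bmod t^{4k-c}.$$
So $\phi$ extends to $V\to P$. Let $\Omega=\Spec R_g[1/Q_0]\subset P$. By (\ref{estimate}) we have $Q_0\in 1+tR_g$, so $\Omega\cap P_0=D_g\times\A^l$. Also $\Omega$ contains $D_g\times\A^1$. By (\ref{estimate}) again, $t^{-3k}\epsilon$ is regular on $\Omega$. Hence
$$\nu=\big(d,\ t,\ g(d)^{-b}t^{-2k}w,\ t^{-3k}\epsilon\big):\Omega\lra V,\qquad d=r(y),$$
is a morphism. The composite $\phi\nu$ is the inclusion of $\Omega$, and $\nu$ restricts to the zero section on $D_g\times\A^1$.

\smallskip\noindent\textit{Step 3: suppleness.}
The first component of $\nu$ lies in $D_g$, whose inclusion in $D$ factors through an affine space. So the inclusion of $\Omega$ in $P$ does too. This covers the points of $P_0$.

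Let $(p_1,t_1)\in P^*$ and fix $d\in D$. Since $Y$ is irreducible, there is $p'\in Y$ with $Q(\iota(d,t_1),p')\neq0$ and $Q(p',p_1)\neq0$. For $k'\gg k$, the map
$$(t,v,v')\mapsto\big(\sigma(\sigma(\iota(d,t),t^{k'}v),t^{k'}v'),\ t\big)$$
extends to a morphism $\A^{1+2M}\to P$. Near $(p_1,t_1)$ it has the section given by $v=t^{-k'}\xi(\iota(d,t),p')$ and $v'=t^{-k'}\xi(p',p)$. Hence $P$ is supple.

\smallskip\noindent\textit{Step 4: the homotopy type.}
For $T$ smooth over $\CC$ with a morphism to $P$, let $\Pi(T)$ be the pushout of $P^*\leftarrow T^*\to T$. For $U\subset D$ open, let $P_U$ be the open subset $P^*\cup(U\times\A^l)$ of $P$. We claim that $\Pi(U\times\A^1)\to P_U$ is an equivalence. The case $U=D$ is the assertion of the proposition.

Both sides take unions of open subsets to pushouts, so we may assume that $U$ is contained in some $D_g$. Let $\Omega_U\subset\Omega$ and $V_U\subset V$ be the open subsets where $d\in U$. We have maps
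$$\Pi(U\times\A^1)\lra\Pi(\Omega_U)\xrightarrow{\ \nu\ }\Pi(V_U)\xrightarrow{\ \phi\ }P_U.$$
The composite of the first two is induced by the zero section, and is an equivalence by $\A^1$-invariance. The composite of the last two is an equivalence because $P_U=P^*\cup\Omega_U$. By the two-out-of-six property, all three maps are equivalences.
\end{proof}

Let $\Rr$ be the class of pointed objects of $\Hh$ which, after forgetting the base point, are equivalent to a stably rational supple affine variety.

\begin{lem}\label{cone}
Let $K\in\Rr$ and let $S$ be a pointed object. Assume that $K\vee S\in\Rr$ or that $S=S^0$. Then the cone of every pointed map $f:S\wedge\GG\to K$ belongs to $\Rr$.
\end{lem}
\begin{proof}
Choose a supple affine model $X$ of $K$ and a model $D$ of $K\vee S$. If $S=S^0$, take $D=X\sqcup\Spec\CC$. Let $\gamma:(K\vee S)\times\GG\to K$ be the projection on $K\times\GG$ and the map induced by $f$ on $S\times\GG$. By Theorem \ref{Oka} it is represented by a morphism $D\times\GG\to X$. So the pushout of $K\times\GG\leftarrow(K\vee S)\times\GG\to K\vee S$ belongs to $\Rr$, by Proposition \ref{gluing}.

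Gluing first along $K\times\GG$ identifies this pushout with that of $K\leftarrow S\wedge\GG_+\to S$. The left map is the composite of $S\wedge\GG_+\to S\wedge\GG$ with $f$, and the pushout of $\GG\leftarrow\GG_+\to S^0$ is contractible. Hence we obtain the cone of $f$.
\end{proof}

Taking $S=S^0$ and $f$ trivial, we see that $K\in\Rr$ implies $K\vee\PP^1\in\Rr$.

\begin{lem}\label{wedge}
Every finite wedge of spheres $S_j:=\PP^1\wedge\GG^{\wedge j}=S^{j+2,j+1}$, with $j\geq0$, belongs to $\Rr$.
\end{lem}
\begin{proof}
For $j\geq1$ let $B_j=\PP^1\wedge\GG^j$. We first show that every wedge $B=B_{j_1}\vee\dots\vee B_{j_r}$ belongs to $\Rr$. Take $n\geq\max j_a$, and put $Y_a=\GG^{j_a}\times\A^{n-j_a}$, $C=\A^1-\{1,\dots,r\}$ and $C_a=C\cup\{a\}$. The open subset
$$U=(C\times\A^n)\cup\bigcup_a(C_a\times Y_a)\subset\A^{n+1}$$
has complement of codimension two, so it belongs to $\Rr$ by Example \ref{codim2}. It is obtained from $C\times\A^n$ by pushouts along the inclusions $C\times Y_a\subset C_a\times Y_a$. Collapsing the line $\A^1\times(1,\dots,1)$ gives $U\simeq\bigvee_a(C_a/C)\wedge Y_a$. By excision $C_a/C\simeq\PP^1$, so $U\simeq B$.

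We now prove, by induction on $m$, that $B\vee W\in\Rr$ for every such $B$ and every finite wedge $W$ of spheres $S_j$ with $j\leq m$. The case $m=0$ follows from the remark before the lemma. Let $m\geq1$, and form $K$ from $B\vee W$ by replacing each summand $S_m$ of $W$ with $B_m$. By (\ref{split}) we have $K\simeq B\vee W\vee(S\wedge\GG)$, where $S$ is a finite wedge of spheres $S_j$ with $0\leq j\leq m-2$. Both $K$ and $K\vee S$ belong to $\Rr$ by induction. By Lemma \ref{cone}, so does the cone $B\vee W$ of the inclusion $S\wedge\GG\to K$.
\end{proof}

\begin{defi}
A pair of integers $(k,q)$ is \textit{admissible} if $q<k\leq2q$. An \textit{admissible cell complex} is a pointed object of $\Hh$ obtained from a finite wedge of spheres $S^{q+1,q}$, with $q\geq1$, by taking finitely many successive cones of maps from spheres $S^{k-1,q}$ with $q+2\leq k\leq2q$. We call these spheres and cones the cells of type $(q+1,q)$ and $(k,q)$, respectively.
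\end{defi}

\begin{teo}\label{cells}
Every admissible cell complex is equivalent in $\Hh$ to a smooth affine variety.
\end{teo}
\begin{proof}
We show that it belongs to $\Rr$, by induction on the sum of $k-q-1$ over its cells. If the sum is zero, this is Lemma \ref{wedge}. Otherwise the complex is the cone of a map $S^{k-1,q}=S\wedge\GG\to K$, where $S=S^{k-2,q-1}$ and $K$ is an admissible cell complex. The pair $(k-2,q-1)$ is admissible, so $K\vee S$ is also an admissible cell complex. Both $K$ and $K\vee S$ have a smaller sum, and Lemma \ref{cone} applies.
\end{proof}

\section{Weights and attaching maps}\label{Sweights}

We now show that rational attaching maps of the right weight come from $\Hh$. Homotopy classes of maps $S^{k,q}\to K$ are hard to compute, and we shall not need to compute them. It is enough to know that, rationally, they are detected by a differential graded Lie algebra (dgla).

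\subsection{Maps from tori}
For a pointed object $K$ of $\Hh$ and a finite set $I$, let $\Yy_K(I)$ be the component of the constant map in $\Map_*(\GG^I,K)$. It is functorial for partial injections of finite sets, which act on tori by permuting coordinates, forgetting them, or setting them equal to $1$.

\begin{lem}\label{diagonal}
The suspended diagonal $\Sigma\GG\to\Sigma\GG^{\wedge3}$ is null in $\Hh$.
\end{lem}
\begin{proof}
By \cite[Theorem 4.2.1]{AHW2}, the presheaf $S_{SL_2}$ computes maps from smooth affine schemes to $SL_2\simeq\Sigma\GG^{\wedge2}$ in the Morel--Voevodsky category. It is therefore also local for the Zariski topology on affine schemes, and maps to $\Sigma\GG^{\wedge2}$ are the same in the two categories. By Morel \cite[Chapters 3 and 7]{Mor}, the first homotopy sheaf of $\Sigma\GG^{\wedge2}$ is $\mathbf{K}_2^{MW}$, the canonical map from $\GG^{\wedge2}$ to it is the symbol $[a][b]$, and pointed maps from $\Sigma\GG$ and from $S^1$ are determined by their classes in $\mathbf{K}_2^{MW}(\GG)$ and $K_2^{MW}(\CC)=K_2(\CC)$.

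Let $\delta:\GG\to\GG^{\wedge2}$ be the diagonal. The relation $[x][x]=[x][-1]$ gives $\Sigma\delta=\Sigma(\mathrm{id}\wedge[-1])$, where $[-1]:S^0\to\GG$. The triple diagonal $(\delta\wedge\mathrm{id})\delta$ thus has suspension $\Sigma(\mathrm{id}\wedge[-1]\wedge[-1])$. This is null, since $\{-1,-1\}=2\{\sqrt{-1},-1\}=0$ in $K_2(\CC)$.
\end{proof}

\begin{lem}\label{nilpotent}
The spaces $\Yy_K(I)$ are nilpotent.
\end{lem}
\begin{proof}
Let $T=\GG^I$ and $m>2|I|$. By (\ref{split}), the identity of $\Sigma T^{\wedge m}$ is a sum of maps, each factoring through the suspension of a projection $T^{\wedge m}\to\GG^{\wedge J_1}\wedge\dots\wedge\GG^{\wedge J_m}$ with non-empty $J_i\subset I$. Some element of $I$ lies in three of the $J_i$. By Lemma \ref{diagonal}, each summand becomes null when composed with the suspended diagonal $\Sigma T\to\Sigma T^{\wedge m}$. Precomposition with a suspension is additive, so this suspended diagonal is null.

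In $\Omega\Yy_K(I)=\Map_*(T,\Omega K)$, an iterated Samelson product of $m$ classes factors through the diagonal $T\to T^{\wedge m}$, and hence vanishes. So $\pi_1\Yy_K(I)$ is nilpotent and acts nilpotently on the higher homotopy groups.
\end{proof}

\subsection{A weighted Lie algebra}
For a pointed connected space $Y$, let $\g(Y)$ be the simplicial Lie algebra of the Malcev completion of its Kan loop group. Let $\lambda Y=N\g(Y)$ be the dgla of normalized chains. This functor preserves weak equivalences. On simply connected spaces it is Quillen's equivalence \cite{Q1}, so it preserves homotopy pushouts, and $\lambda S^k$ is equivalent to the free Lie algebra on a generator of degree $k-1$.

The logarithm gives natural maps $h:\pi_c(Y)\to H_{c-1}(\lambda Y)$, for $c\geq1$, with $h(f^n)=nh(f)$. If $Y$ is nilpotent, the Malcev completion of its loop group is a model for the loops on its rationalization \cite[IV.4.1 and V.3.1]{BK}. In this case every homology class has a non-zero multiple in the image of $h$, and $h(f)=0$ only if $f$ has finite order.

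A dgla or cdga is \textit{weighted} if it has a decomposition $\bigoplus_qL_q$ into subcomplexes which is additive for products. We say that $L_q$ has \textit{weight} $2q$. We work in the $\infty$-categories obtained by inverting quasi-isomorphisms.

\begin{prop}\label{Lie}
There are a functor $\fL$ from pointed objects of $\Hh$ to weighted dgla's with $\fL(\ast)\simeq0$, a natural morphism $\varepsilon:\fL(K)\to\lambda|K|$ for $|K|$ connected, and natural classes $\langle f\rangle\in H_{k-1}(\fL(K)_q)$ for pointed maps $f:S^{k,q}\to K$ with $k>q\geq1$, such that:
\begin{enumerate}[(1)]
\item $\varepsilon\langle f\rangle=\pm h(|f|)$.
\item Every class in $H_{k-1}(\fL(K)_q)$ has a non-zero multiple of the form $\langle f\rangle$.
\end{enumerate}
\end{prop}
\begin{proof}
Represent $I\mapsto\Yy_K(I)$ by a strict diagram. For $i\in I$, setting the $i$-th coordinate equal to $1$ induces an idempotent endomorphism $\pi_i$ of $\lambda\Yy_K(I)$. These commute. Let $\fl(I)$ be the intersection of their kernels. It is the image of $\prod(1-\pi_i)$, so its homology is the intersection of the kernels of the $\pi_i$ in homology.

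For disjoint sets $I$ and $J$, pulling back along the two projections of $\GG^{I\sqcup J}$ and taking the bracket gives a map $\fl(I)\otimes\fl(J)\to\fl(I\sqcup J)$. These maps satisfy antisymmetry and the Jacobi identity. With $e$ a symbol of degree one and $[q]=\{1,\dots,q\}$, they define a weighted dgla
$$\fL(K)=\bigoplus_{q\geq1}\fL(K)_q,\qquad \fL(K)_q=\fl([q])\otimes_{\mathfrak{S}_q}(\QQ e)^{\otimes q}.$$
This construction preserves objectwise weak equivalences of diagrams, so it is a functor of $K$. A map $f:S^{k,q}\to K$ gives an element of $\pi_{k-q}\Yy_K([q])$ which is killed by all the $\pi_i$. We put $\langle f\rangle=h(f)\otimes e^{\otimes q}$.

Let us prove (2). Every class has the form $\zeta\otimes e^{\otimes q}$ with $\zeta\in H_{k-q-1}(\fl([q]))$. By Lemma \ref{nilpotent}, a non-zero multiple of $\zeta$ is $h(f)$ for some $f:\Sigma^{k-q}\GG^q\to K$, and each $\pi_if$ has finite order. Replacing $f$ by a power, we may assume that every $\pi_if$ is trivial. By (\ref{split}), $f$ is uniquely an ordered product of classes $f_J$ pulled back from $\Sigma^{k-q}\GG^{\wedge J}$, and $\pi_if$ is the product of those with $i\notin J$. Hence $f_J$ is trivial for $J\neq[q]$, and $f$ factors through $S^{k,q}$.

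It remains to define $\varepsilon$. Put $\g=\g(|K|)$. Let $S^1$ be the simplicial circle and let $\g^I=\Map_*((S^1)^I,\g)$, which is a limit of nilpotent simplicial Lie algebras. Realization and the completion map $|K|\to B\exp\g$ give maps, natural in $I$ and $K$,
$$\Yy_K(I)\lra\Map_*((S^1)^I,B\exp\g)_0\simeq B\exp\g^I.$$
The counit from the Kan loop group of $B\exp\g^I$ to $\exp\g^I$ extends to the Malcev completion. So we obtain a morphism of diagrams of dgla's $\lambda\Yy_K(I)\to N\g^I$.

Now identify $e$ with the fundamental cycle of $S^1$. Evaluation and the shuffle map give chain maps $N\g^I\otimes(\QQ e)^{\otimes I}\to N\g$. Since the shuffle map is associative and symmetric, they are invariant under permutations of $I$ and compatible with the brackets above. Their sum defines $\varepsilon$. It sends $\langle f\rangle$ to the value of $|f|$ on the fundamental class of the torus, which gives (1).
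\end{proof}

\begin{teo}\label{lift}
Let $L=(\LL(v_1,\dots,v_n),d)$ be a weighted free dgla with decomposable differential, where $v_i\in L_{q_i}$ has degree $k_i-1$ and each $(k_i,q_i)$ is admissible. There is an admissible cell complex $K$, with cells of types $(k_i,q_i)$, such that $\lambda|K|\simeq L$.
\end{teo}
\begin{proof}
Every non-zero homogeneous element of $L_q$ has degree at least $q$. So $dv_i=0$ when $k_i=q_i+1$. Put these generators first, and order the others by degree. Then $v_1,\dots,v_i$ generate a sub-dgla $L^i$. We construct complexes $K_i$ and weighted morphisms $s_i:L^i\to\fL(K_i)$ such that $\varepsilon s_i$ is a quasi-isomorphism. We start with $K_0=\ast$. All the spaces $|K_i|$ will be simply connected. Write $(k,q)$ for the type of $v=v_{i+1}$.

If $k=q+1$, put $K_{i+1}=K_i\vee S^{k,q}$ and send $v$ to a cycle representing the class of the inclusion of $S^{k,q}$. Then $\varepsilon s_{i+1}$ is a quasi-isomorphism, by Proposition \ref{Lie}(1) and because $\lambda$ preserves wedges.

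Suppose that $k\geq q+2$, and put $S=S^{k-1,q}$. By Proposition \ref{Lie}(2), there are $f:S\to K_i$ and an integer $N\neq0$ with $\langle f\rangle=N[s_i(dv)]$. Let $K_{i+1}$ be the cone of $f$. Let $z$ be a generator of degree $k-2$ and weight $2q$. Map $\LL(z)$ to $L^i$ by $z\mapsto dv$, and to $\fL(S)$ by a cycle representing $\frac1N\langle\mathrm{id}_S\rangle$. The two composites to $\fL(K_i)$ are homotopic, so we obtain a morphism of diagrams
$$\big(0\leftarrow\LL(z)\to L^i\big)\lra\big(\fL(\ast)\leftarrow\fL(S)\to\fL(K_i)\big).$$
The homotopy pushout of the source is $L^{i+1}$, and we get $s_{i+1}:L^{i+1}\to\fL(K_{i+1})$. After composing with $\varepsilon$, the morphism of diagrams is a quasi-isomorphism at each vertex. Since $|S|\simeq S^{k-1}$ with $k\geq4$, the functor $\lambda$ preserves the pushout defining $|K_{i+1}|$. Hence $\varepsilon s_{i+1}$ is a quasi-isomorphism.
\end{proof}

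\section{Realization of rational homotopy types}\label{Sreal}

We say that a space $K$ \textit{has admissible weights} if $\Aa_{pl}(K)$ is quasi-isomorphic to a weighted cdga $A$ such that, for $k>0$, we have $H^k(A_q)=0$ unless $(k,q)$ is admissible. In other words, the weights on $H^k$ are even and lie in $[k,2k)$.

\begin{teo}\label{main}
For a simply connected finite CW-complex $K$, the following are equivalent.
\begin{enumerate}[(1)]
\item $K$ has admissible weights.
\item $K$ is rationally homotopy equivalent to a simply connected smooth affine variety $X$ such that $Gr^WH^k(X;\QQ)$ is a sum of Tate structures $\QQ(-q)$ with $q<k$, for all $k>0$.
\item There is a smooth variety $X$ with $\Aa_{pl}(X)\simeq\Aa_{pl}(K)$ such that all weights of $H^k(X;\QQ)$ are even and smaller than $2k$, for all $k>0$.
\end{enumerate}
Given a model $A$ as in (1), one can choose $X$ in (2) so that $\dim Gr^W_{2q}H^k(X;\QQ)=\dim H^k(A_q)$.
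\end{teo}
\begin{proof}
Assume (1). Replacing $A$ by its minimal model, which is again weighted, we may assume that it is of finite type, with $A^0=\QQ$ and $A^1=0$. Quillen's construction on the dual coalgebra of $A$ is a weighted Lie model of $K$ (see \cite[\S22]{FHT} and \cite{Ma}). Its minimal model $L$ has $\dim H^k(A_q)$ generators of degree $k-1$ in $L_q$, for each $k>0$. By Theorem \ref{lift} there is an admissible cell complex $K'$ with $\lambda|K'|\simeq L$. By Theorem \ref{cells}, $K'$ is equivalent in $\Hh$ to a smooth affine variety $X$. So $X(\CC)\simeq|K'|$ is simply connected and rationally equivalent to $K$.

The equivalence also holds in Voevodsky's category of motives. Thus the reduced motive of $X$ is an iterated extension of motives $\ZZ(q)[k]$, one for each cell of type $(k,q)$. Apply the Hodge realization \cite{Hu}. The number of cells of dimension $k$ is $b_k(X)$, so all connecting maps vanish in rational cohomology. Hence $Gr^WH^k(X;\QQ)$ has one summand $\QQ(-q)$ for each cell of type $(k,q)$. This proves (2) and the last assertion.

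Clearly (2) implies (3). Assume (3). By Morgan's theorem \cite[\S10]{Mo} (see also \cite{CG}), $\Aa_{pl}(X)$ is quasi-isomorphic over $\QQ$ to the first term of its weight spectral sequence. This cdga is graded by weights and has cohomology $Gr^WH^*(X;\QQ)$. Its subalgebra of even weight is therefore a model of $K$. The weights of $H^k$ are at least $k$ because $X$ is smooth \cite{De}. This proves (1).
\end{proof}

By \cite{CC}, purity forces a projective variety to be formal. For smooth affine varieties with pure cohomology in even degrees, there is no restriction at all on the cohomology ring.

\begin{cor}\label{even}
Let $R$ be a finite-dimensional graded commutative $\QQ$-algebra concentrated in non-negative even degrees, with $R^0=\QQ$. There is a formal simply connected smooth affine variety $X$ with $H^*(X;\QQ)\cong R$, for which the cycle map $CH^*(X)\to H^{2*}(X;\ZZ)$ is an isomorphism.
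\end{cor}
\begin{proof}
The cdga $(R,0)$ is a model of a simply connected finite complex. Give $R^{2q}$ the weight $2q$. The variety $X$ of Theorem \ref{main} then has only cells of types $(2q,q)$. The motivic cohomology groups $H^{2i+1}(\Spec\CC,\ZZ(i))$ vanish, so the motive of $X$ is a direct sum of motives $\ZZ(q)[2q]$. This gives the assertion on the cycle map.
\end{proof}

\begin{example}[Coformal spaces]
Let $K$ be a simply connected finite complex whose minimal model has a purely quadratic differential. Give each generator of degree $k$ the weight $2(k-1)$. The differential preserves weights, and sums of admissible pairs are admissible. Hence $K$ is rationally equivalent to a smooth affine variety.
\end{example}

\begin{example}[Highly connected spaces]
Let $K$ be an $(r-1)$-connected finite complex of dimension at most $3r-2$, with $r\geq2$. Then $K$ is formal \cite[Proposition 2.99]{FOT}, and all triple products of classes of positive degree vanish. Give the decomposable classes in $H^k$ the weight $2(k-2)$, and a complement to them the weight $2(k-1)$. These weights are admissible, so $K$ is rationally equivalent to a smooth affine variety. For $r=2$ this includes Anick's complex \cite{An}. Thus there is a simply connected smooth affine variety whose loop space has an irrational Poincar\'e series.
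\end{example}

Theorem \ref{cells} is an integral statement. In low dimensions the attaching maps can be lifted without passing to multiples.

\begin{teo}\label{four}
Let $K$ be a simply connected finite complex of dimension at most four with $H_2(K;\ZZ)$ torsion free. Then $K$ is homotopy equivalent to a smooth affine variety. In particular, this holds for every simply connected closed $4$-manifold.
\end{teo}
\begin{proof}
Up to homotopy, $K$ is obtained by attaching $4$-cells to a finite wedge of $2$-spheres and $3$-spheres. This wedge is the realization of a wedge $W$ of copies of $S^{2,1}$ and $S^{3,2}$. The group $\pi_3|W|$ is generated by the inclusions of the $3$-spheres, the Hopf maps of the $2$-spheres and the Whitehead products of pairs of $2$-spheres. These are realized by the identity of $S^{3,2}$, by $\A^2-0\to\PP^1$ and by the Whitehead product $\Sigma\GG\wedge\GG\to\Sigma\GG\vee\Sigma\GG$. Since $S^{3,2}$ is a suspension, every element of $\pi_3|W|$ is realized by a map $S^{3,2}\to W$. So $K$ is the realization of an admissible cell complex, and Theorem \ref{cells} applies.
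\end{proof}

\section{The top weight}\label{Stop}

Every formal space satisfies Morgan's inequalities, since one may give $H^k$ the weight $2k$. In a smooth variety, classes of this weight are detected on tori, and this imposes further conditions on the cup product. We use it to show that the strict inequality in Theorem \ref{main} cannot be dropped.

\begin{teo}
The closed simply connected manifold $M=\CC\PP^4\,\#\,\CC\PP^4\,\#\,(S^3\times S^5)$ is formal, but no smooth variety has rational cohomology ring isomorphic to $H^*(M;\QQ)$.
\end{teo}
\begin{proof}
A connected sum of simply connected formal manifolds is formal \cite[Chapter 3]{FOT}. Suppose that $X$ is smooth with $H^*(X;\QQ)\cong H^*(M;\QQ)$. The groups $H^3$ and $H^5$ have dimension one, so they have even weights, at least $4$ and $6$ respectively. Their product spans $H^8$, which therefore has Hodge type $(r,r)$ with $r\geq5$.

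The space $H^2$ has a basis $x_1,x_2$ with $x_1x_2=0$, with $x_1^2$ and $x_2^2$ linearly independent, and with $x_1^4,x_2^4\neq0$. So $\CC x_1$ and $\CC x_2$ are the only lines in $H^2(X;\CC)$ annihilated by a non-zero element of $H^2(X;\CC)$. Deligne's bigrading of $H^*(X;\CC)$ is multiplicative, and so defines an action of a connected torus by algebra automorphisms. This action preserves both lines. Hence each $x_i$ is homogeneous, of type $(r/4,r/4)$. As $5\leq r\leq8$, we get $r=8$, and $H^8$ has weight $16$.

Choose a compactification of $X$ whose boundary is a simple normal crossings divisor. By \cite[\S3.2]{De}, the iterated residues along the $8$-fold intersections of boundary components are jointly injective on $Gr^W_{16}H^8$. These residues are given by integration over small tori. So there is a map $\tau:(S^1)^8\to X$ with $\tau^*\neq0$ on $H^8$. The classes $\omega_i=\tau^*x_i\in\Lambda^2\QQ^8$ satisfy $\omega_i^4\neq0$ and $\omega_1\omega_2=0$. But $\omega_1$ is a symplectic form in dimension $8$, so multiplication by $\omega_1$ is injective on $\Lambda^2\QQ^8$. This is a contradiction.
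\end{proof}

By contrast, $S^3\times S^5$ is homotopy equivalent to $(\A^2-0)\times(\A^3-0)$, and $\CC\PP^4\,\#\,\CC\PP^4$ is rationally equivalent to a smooth affine variety by Corollary \ref{even}.

\begin{thebibliography}{DGMS}

\bibitem[An]{An} D. Anick, \textit{A counterexample to a conjecture of Serre}, Ann. of Math. 115 (1982).

\bibitem[ADF]{ADF} A. Asok, B. Doran and J. Fasel, \textit{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017), 1890--1925.

\bibitem[AHW1]{AHW1} A. Asok, M. Hoyois and M. Wendt, \textit{Affine representability results in $\A^1$-homotopy theory, I: vector bundles}, Duke Math. J. 166 (2017).

\bibitem[AHW2]{AHW2} A. Asok, M. Hoyois and M. Wendt, \textit{Affine representability results in $\A^1$-homotopy theory, II: principal bundles and homogeneous spaces}, Geom. Topol. 22 (2018).

\bibitem[Ban]{Ban} J. Banecki, \textit{Retract rational varieties are uniformly retract rational}, preprint, 2024.

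\bibitem[Bar]{Bar} M. G. Barratt, \textit{Twisted Lie algebras}, in Lecture Notes in Math. 658, Springer, 1978.

\bibitem[BK]{BK} A. K. Bousfield and D. M. Kan, \textit{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[CC]{CC} D. Chataur and J. Cirici, \textit{Rational homotopy of complex projective varieties with normal isolated singularities}, arXiv:1503.05347.

\bibitem[CG]{CG} J. Cirici and F. Guill\'en, \textit{$E_1$-formality of complex algebraic varieties}, Algebr. Geom. Topol. 14 (2014), 3049--3079.

\bibitem[Co]{Co} F. R. Cohen, \textit{On combinatorial group theory in homotopy}, in Contemp. Math. 188, Amer. Math. Soc., 1995.

\bibitem[De]{De} P. Deligne, \textit{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \textit{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

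\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \textit{Rational homotopy theory}, Springer, 2001.

\bibitem[FOT]{FOT} Y. F\'elix, J. Oprea and D. Tanr\'e, \textit{Algebraic models in geometry}, Oxford University Press, 2008.

\bibitem[Fo]{Fo} F. Forstneri\v{c}, \textit{Holomorphic flexibility properties of complex manifolds}, Amer. J. Math. 128 (2006).

\bibitem[Gr]{Gr} M. Gromov, \textit{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. 2 (1989).

\bibitem[HW]{HW} R. Hu and G. Wang, \textit{$\QQ_p$-homotopy types and applications to topology and algebraic geometry}, arXiv:2608.25389.

\bibitem[Hu]{Hu} A. Huber, \textit{Realization of Voevodsky's motives}, J. Algebraic Geom. 9 (2000); corrigendum, 13 (2004).

\bibitem[KZ]{KZ} S. Kaliman and M. Zaidenberg, \textit{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups 4 (1999).

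\bibitem[Ma]{Ma} M. Majewski, \textit{Rational homotopical models and uniqueness}, Mem. Amer. Math. Soc. 143 (2000).

\bibitem[Mor]{Mor} F. Morel, \textit{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[MV]{MV} F. Morel and V. Voevodsky, \textit{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem[Mo]{Mo} J. W. Morgan, \textit{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES 48 (1978), 137--204.

\bibitem[Q1]{Q1} D. Quillen, \textit{Rational homotopy theory}, Ann. of Math. 90 (1969), 205--295.

\bibitem[Q2]{Q2} D. Quillen, \textit{Projective modules over polynomial rings}, Invent. Math. 36 (1976).

\bibitem[Wi]{Wi} J. Winkelmann, \textit{On automorphisms of complements of analytic subsets in $\CC^n$}, Math. Z. 204 (1990).

\end{thebibliography}

\end{document}
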